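\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Lem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Maximality of $\Aut(\overline{M}_{0,n})$]{The automorphism group of $\overline{M}_{0,n}$ is a maximal finite subgroup of the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
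For $n\geq7$ we prove that the group $S_n$, acting on $M_{0,n}$, is a maximal finite subgroup of the Cremona group of rank $n-3$ and is its own normalizer. We also prove that $(\PP^1)^n/\!/\PGL_2$ is $S_n$-birationally superrigid, and that the general fibres of every nontrivial $S_n$-equivariant rational fibration of $M_{0,n}$ are of general type.
\end{abstract}

\maketitle

\section{Introduction}

Bruno and Mella \cite{BM} proved that, for $n\geq5$, every automorphism of $\overline{M}_{0,n}$ is a permutation of the marked points, and Massarenti \cite{Ma} treated higher genus. The tropical analogues are due to Abreu and Pacini \cite{AP} in genus $0$ and to Kannan \cite{Ka} in general. There are similar theorems for Hassett spaces \cite{MM} and for the symmetric GIT quotient $Q_n=(\PP^1)^n/\!/\PGL_2$ \cite{BoM}. Each of these results concerns particular compactifications. Abreu and Pacini asked, for an arbitrary toroidal variety, when all automorphisms are toroidal, and when the toroidal ones are detected by the skeleton.

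Since $M_{0,n}$ is rational, the automorphism groups of all its birational models lie in one very large group, the Cremona group $\Bir(M_{0,n})\simeq\Bir(\PP^{n-3})$. The position of a finite group $G$ in a Cremona group is studied through the Mori fibre spaces on which it acts. A $G$-Fano variety is \emph{$G$-birationally superrigid} if every equivariant birational map from it to a $G$-Mori fibre space is an isomorphism. The quintic del Pezzo surface $Q_5$ has this property for $G=S_5$, see \cite{DI}. Cheltsov and Shramov \cite{CS} proved it for the Segre cubic $Q_6$ and the groups $A_6$ and $S_6$, see also \cite{Av}. For general $n$, Keel and McKernan \cite{KMc} determined the symmetric effective cone of $\overline{M}_{0,n}$, and Hassett, Tschinkel and Zhang \cite{HTZ} showed that the action of $S_n$ is stably linearizable exactly when $n$ is odd. To our knowledge, superrigidity of $Q_n$ was not known for any $n\geq7$.

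We address two questions.
\begin{enumerate}
\item Can the group $S_n$ be enlarged by passing to another birational model of $M_{0,n}$?
\item Which Fano models and which fibrations of $M_{0,n}$ are compatible with $S_n$?
\end{enumerate}
Let $n\geq7$. We prove in Theorem \ref{thm:main} that $S_n$ lies in no larger finite, or even algebraic, subgroup of $\Bir(M_{0,n})$, and that it is its own normalizer. Moreover $Q_n$ is the only equivariant Fano model with canonical singularities, and every nontrivial equivariant fibration has fibres of general type. In particular $Q_n$ is $S_n$-birationally superrigid. It follows that, for every equivariant toroidal compactification of every $S_n$-stable open subset of $M_{0,n}$, the group of toroidal automorphisms is $S_n$ and acts faithfully on the skeleton.

The proof follows the Noether--Fano method. The idea of rescaling a non-canonical pair and counting its non-klt points with Nadel vanishing comes from work of Cheltsov and Shramov, and we use it in the form found in \cite[Section 3]{CSZ}. Cutting a non-klt locus down to points is as in \cite{dFEM}. The new step is to fix some of the marked points and to apply Schur--Weyl duality to the others. This gives an estimate that does not depend on $n$.

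Our arguments say nothing about infinite groups of automorphisms that fix no base point free class. We return to this in the last section, where we also prove superrigidity for the alternating group when $n\geq20$.

\section{Preliminaries}

We work over $\CC$ and assume $n\geq7$. Set $X=(\PP^1)^n$, with coordinates $x_1,\ldots,x_n$. A subvariety of $X$, or a multihomogeneous form, is \emph{invariant} if it is preserved by the diagonal action of $\SL_2$. As $\SL_2$ is connected, the components of an invariant closed subset are invariant. The \emph{clusters} of an irreducible subvariety $Z\subset X$ are the classes of the relation ``$x_i=x_j$ on $Z$'' on $\{1,\ldots,n\}$. A cluster is \emph{nontrivial} if it has at least two elements.

Let $X^+\subset X$ be the open set where no point of $\PP^1$ occurs more than $n/2$ times among the coordinates, and $x_1$ occurs fewer than $n/2$ times. This is both the stable and the semistable locus for the weights $(1+\epsilon,1,\ldots,1)$. Its complement has codimension at least $3$, and its points have at least three distinct coordinates. The quotient $X^+\to Q^+$ is a principal $\PGL_2$-bundle over a smooth projective variety. The natural morphism $Q^+\to Q:=Q_n$ is an isomorphism for odd $n$ and a small resolution for even $n$.

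Thus effective Weil divisors on $Q$ are given by invariant forms, and their classes by the multidegrees of these forms. The $\QQ$-divisor class $H=(1,\ldots,1)$ is ample and spans the $S_n$-invariant classes, and $K_Q=-2H$. We also write $H$ for the class $(1,\ldots,1)$ on any product of lines.

An \emph{$S_n$-model} is a normal projective variety $Y$ with a birational map $M_{0,n}\dashrightarrow Y$ under which all elements of $S_n$ become automorphisms of $Y$.

\begin{Rem}\label{rem:cross}
If $\varphi\in\Bir(M_{0,n})$ multiplies every cross-ratio by a constant, then $\varphi$ is the identity. Indeed, if $\lambda$ is a cross-ratio then so is $1-\lambda$. Hence all the constants are $1$, and cross-ratios generate the function field.
\end{Rem}

The next result is due to Bolognesi and Massarenti \cite{BoM}. We include a short proof.

\begin{Prop}\label{prop:aut}
We have $\Aut(Q)=S_n$.
\end{Prop}
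\begin{proof}
The ring of invariant forms is generated by the equations of the divisors $D_{ij}=\{x_i=x_j\}$. Hence the extremal rays of the effective cone of $Q$ are spanned by the $D_{ij}$, and $D_{ij}$ is the only prime divisor on its ray. So an automorphism $\varphi$ permutes the $D_{ij}$. The divisor $D_{ij}+D_{kl}$ moves if and only if $\{i,j\}$ and $\{k,l\}$ are disjoint. For $n\geq5$, a permutation of the pairs that preserves disjointness comes from $S_n$. We may therefore assume that $\varphi$ preserves every $D_{ij}$, and then Remark \ref{rem:cross} applies.
\end{proof}

Let $q\colon X\to X/S_n=\PP^n$ be the map to the space of binary forms of degree $n$. It is \'etale where the coordinates are distinct. It identifies forms of degree $d$ on $\PP^n$ with symmetric forms of degree $d$ in each variable. The representation $\Sym^n\CC^2$ is irreducible. So $\PP^n$ contains no proper nonempty invariant linear subspace, and at most one invariant quadric. In particular, for an invariant irreducible $Z\subset X$ of codimension $r$, the variety $q(Z)$ spans $\PP^n$, and thus
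\begin{equation}\label{eq:deg}
\deg q(Z)\geq r+1.
\end{equation}

A \emph{slice} of dimension $r$ is a subvariety $T=(\PP^1)^r\times\{(t_{r+1},\ldots,t_n)\}$ of $X$, where the $t_j$ are general. It misses any given closed subset of codimension greater than $r$. It meets a given closed subset of codimension $r$ transversally, in a finite set.

\begin{Lem}\label{lem:slice}
Let $Z\subset X$ be invariant and irreducible of codimension $r$, with at least three clusters. After renumbering the coordinates, the following hold for a slice $T$ of dimension $r$.
\begin{enumerate}
\item The set $Z\cap T$ is nonempty. Each cluster contains at most one index greater than $r$, and each of the three largest clusters contains exactly one.
\item If $Z$ has no nontrivial cluster, then $q^{-1}(q(Z))\cap T$ has $r!\deg q(Z)$ points.
\end{enumerate}
\end{Lem}
\begin{proof}
Choose one coordinate from each of the three largest clusters. Since $\PGL_2$ is $3$-transitive, they are algebraically independent on $Z$. Extend them to a transcendence basis of $\CC(Z)$ consisting of coordinates, and call this basis $x_{r+1},\ldots,x_n$. This gives (1). The map $q$ sends $T$ with degree $r!$ onto a linear subspace $\PP^r$, so (2) follows from the projection formula.
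\end{proof}

We use the terminology of \cite{KM} for singularities. For a prime divisor $E$ over a variety $Y$ we write $a(E)$ for its discrepancy. A pair $(Y,D)$ is klt if $\ord_ED<a(E)+1$ for all $E$.

\begin{Rem}\label{rem:disc}
Let $Y$ be smooth, and let the centre $Z$ of $E$ have codimension $r\geq2$. Then $a(E)$ is an integer and $a(E)\geq r-1$, with equality only if $\ord_E=\mult_Z$. If $r=2$, then
\[
\ord_ED\leq a(E)\mult_ZD
\]
for every effective divisor $D$. To see this, localize at $Z$ and extract $E$ by blowing up points, with exceptional divisors $E_i$. Then $a(E)=\sum\ord_EE_i$ and $\ord_ED=\sum m_i\ord_EE_i$, where the multiplicities $m_i$ of the strict transforms of $D$ are at most $\mult_ZD$.
\end{Rem}

\begin{Lem}\label{lem:nadel}
Let $D$ be an effective $\QQ$-divisor on $X$ of class $cH$, with $c<3$. Let $Z'$ be a union of irreducible components of codimension $r$ of the non-klt locus of $(X,D)$, and let $T$ be a slice of dimension $r$. Then the finite set $Z'\cap T$ imposes independent conditions on the space $(\CC^2)^{\otimes r}$ of multilinear forms on $T$.
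\end{Lem}
\begin{proof}
Multiplier ideals commute with restriction to a general fibre \cite[Theorem 9.5.35]{La}. So the points of $Z'\cap T$ are isolated points of the scheme defined by the multiplier ideal $\mathcal J$ of $(T,D|_T)$. The class $H-K_T-D|_T=(3-c)H$ is ample. Hence $H^1(T,\mathcal J(H))=0$ by Nadel vanishing \cite[Theorem 9.4.8]{La}, and multilinear forms surject onto the sections of $H$ on this scheme.
\end{proof}

\section{The result}

Until Corollary \ref{cor:terminal} we fix a nonzero vector space $V$ of symmetric invariant forms of degree $d>0$ in each variable, with no common factor. We write $\ord_EV$ and $\mult_ZV$ for the values taken on a general element of $V$.

\begin{Prop}\label{prop:lct}
If $E$ is a prime divisor over $X^+$, then $3\ord_EV\leq d\,(a(E)+1)$.
\end{Prop}
\begin{proof}
Choose pairwise coprime $F_1,F_2,F_3\in V$ and a rational number $0<c<3$. Set
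\[
D=\frac{c}{3d}\operatorname{div}(F_1F_2F_3).
\]
It is enough to show that $(X,D)$ is klt on $X^+$, since we can then let $c$ tend to $3$.

The coefficients of $D$ are at most $c/3<1$, so the non-klt locus has codimension at least $2$. This locus is invariant and $S_n$-stable. Suppose that a component $Z$ of it, of codimension $r$, meets $X^+$. Then $Z$ has at least three clusters, each with at most $n/2$ elements, and $n-r=\dim Z\geq3$. Number the coordinates as in Lemma \ref{lem:slice}, and let $\Sigma$ be the intersection of $T$ with the union of the $S_n$-translates of $Z$. By Lemma \ref{lem:nadel}, we have a surjection of $S_r$-modules
\[
(\CC^2)^{\otimes r}\longrightarrow H^0(\Sigma,H|_\Sigma).
\]

First, no point $p\in\Sigma$ has three distinct coordinates. Otherwise, take a multilinear form that vanishes on $\Sigma\setminus\{p\}$ but not at $p$, and antisymmetrize it in the three corresponding variables. The result does not vanish at $p$, which contradicts $\bigwedge^3\CC^2=0$.

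So, up to order, each point of $\Sigma$ has $k$ coordinates equal to some $u$ and $l$ coordinates equal to some $v\neq u$, with $k\geq l\geq0$ and $k+l=r$. We call $(k,l)$ its type. We claim that
\begin{equation}\label{eq:orbits}
\Sigma\text{ contains at most }k-l+1\text{ orbits of }S_r\text{ of type }(k,l).
\end{equation}
Indeed, the stabilizer $S_k\times S_l$ of such a point acts trivially on the fibre of $H$. Hence each orbit contributes the permutation module $\CC[S_r/(S_k\times S_l)]$, which contains the irreducible module with Young diagram $(k,l)$. By Schur--Weyl duality \cite[Lecture 6]{FH}, this irreducible module occurs $k-l+1$ times in $(\CC^2)^{\otimes r}$.

Now take $p\in Z\cap T$, of type $(k,l)$. Every nontrivial cluster of $Z$ contains an index at most $r$, so there are at most two nontrivial clusters. By our numbering, each of them contains exactly one index greater than $r$. We have three cases.

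In the first case $k>l$. Then $k\geq2$, so $u=t_j$ for some $j>r$, and $Z$ has a cluster with $k+1$ elements. Permuting the indices greater than $r$, we find for every $j>r$ a point of $\Sigma$ of type $(k,l)$ with $u=t_j$. These points lie in distinct orbits. So \eqref{eq:orbits} gives $n-k-l\leq k-l+1$. This means $k+1>n/2$, a contradiction.

In the second case $k=l$ and $Z$ has a nontrivial cluster. Then some $t_j$ is a coordinate of $p$. Permuting as before, we see that every $t_j$ is a coordinate of a point of $\Sigma$ of type $(k,k)$. By \eqref{eq:orbits} these points form a single orbit. Hence $n-r\leq2$, a contradiction.

In the third case $k=l$ and all clusters are trivial. Then $r=2$, all points of $\Sigma$ have type $(1,1)$, and $|\Sigma|=2$ by \eqref{eq:orbits}. Lemma \ref{lem:slice}(2) gives $\deg q(Z)=1$, which contradicts \eqref{eq:deg}.
\end{proof}

Proposition \ref{prop:lct} will take care of all divisors with $a(E)\geq3$. For the others we need to bound multiplicities in codimension $2$ and $3$. Let $\Delta_k=\{x_1=\cdots=x_k\}$ and $m_k=\mult_{\Delta_k}V$. The first part of the next lemma is a weak form of the inequalities for symmetric divisors in \cite{KMc}.

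\begin{Lem}\label{lem:diag}
We have
\[
m_3\leq\frac{2d}{n-2}\qquad\text{and}\qquad m_4\leq m_3+\frac{3d}{n-3}.
\]
If $Z$ is an invariant prime divisor of $\Delta_3$ with no cluster of four elements, then $\mult_ZV\leq m_3+d/2$.
\end{Lem}
\begin{proof}
Let $F\in V$ be general. In affine coordinates, put $x_1=z$ and $x_i=z+y_i$ for $2\leq i\leq k$, and write
\[
F=\sum_\alpha F_\alpha(z,x_{k+1},\ldots,x_n)\,y^\alpha .
\]
Each $F_\alpha$ has degree at most $kd$ in $z$ and at most $d$ in each $x_j$, and is symmetric in the $x_j$. Fix $\alpha$ with $|\alpha|=m_k$ and $F_\alpha\neq0$. For every invariant irreducible $Z\subset\Delta_k$ we have
\begin{equation}\label{eq:lead}
\mult_ZF_\alpha\geq\mult_ZV-m_k .
\end{equation}
Applying this to the $n-k$ divisors $\{z=x_j\}$, we get $(n-k)(m_{k+1}-m_k)\leq kd$. As $V$ has no common factor, $m_2=0$, and the first two inequalities follow.

Now let $k=3$, and let $Z$ be as in the statement. Let $G$ be the equation in $\Delta_3$ of the union of the translates of $Z$ under permutations of $x_4,\ldots,x_n$. It is an invariant form, symmetric or alternating in these variables. Say it has degree $e$ in $z$ and $b$ in each $x_j$. There is no nonconstant invariant in $z$ alone, so $b\geq1$. If $b=1$, then $G$ cannot be alternating, so it is an invariant element of $\Sym^e\CC^2\otimes\Sym^{n-3}\CC^2$. By Schur's lemma it is then proportional to $\prod_j(z-x_j)$, which we have excluded. Hence $b\geq2$. By \eqref{eq:lead} and symmetry, $F_\alpha$ is divisible by $G^{\mult_ZV-m_3}$. Comparing degrees in $x_4$ gives the result.
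\end{proof}

\begin{Prop}\label{prop:two}
If $Z\subset X$ is invariant and irreducible of codimension $2$, then $\mult_ZV<d/2$.
\end{Prop}
\begin{proof}
Set $m=\mult_ZV$. If $Z$ has a cluster of three elements, then it is a translate of $\Delta_3$, and $m\leq2d/5$ by Lemma \ref{lem:diag}.

Suppose that the largest cluster has two elements, and take a slice $T$ as in Lemma \ref{lem:slice}. If there are two nontrivial clusters, the translates of $Z$ contain the $(n-2)(n-3)$ points $(t_i,t_j)$ of $T$ with $i\neq j$. If there is only one, they contain points $(t_j,v_j)$ and $(v_j,t_j)$ for every $j$, with $v_j\notin\{t_3,\ldots,t_n\}$. In both cases we get at least $2(n-2)$ points of multiplicity at least $m$. Two general elements of $V$ cut on $T$ curves of bidegree $(d,d)$ with no common component. Hence $2(n-2)m^2\leq2d^2$, and $m\leq d/\sqrt5$.

Finally, suppose that all clusters are trivial and that $m\geq d/2$. View $V$ as a space of forms of degree $d$ on $\PP^n$. It has multiplicity $m$ along $q(Z)$, so $m^2\deg q(Z)\leq d^2$. By \eqref{eq:deg}, the degree of $q(Z)$ is $3$ or $4$.

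A nondegenerate variety of codimension $2$ and degree $3$ is a cone over a smooth scroll of dimension at most $3$, see \cite{EH}. Since $\dim q(Z)\geq5$, the vertex would be a proper nonempty invariant linear subspace. So the degree is $4$.

Let $M$ be the hypersurface defined by any nonzero element of $V$, and let $M'$ be an irreducible component of it. A general plane meets $q(Z)$ in four points, no three of them collinear, and meets $M'$ in an irreducible curve $C$ of degree $\deg M'$. Suppose that $C$ is not a line. Then the conic through the four points and a general point of $C$ is smooth. It lies in $M$, because $4m+1>2d$, and so it equals $C$. Thus $\deg M'\leq2$. Since $M'$ is invariant, it is the unique invariant quadric. This quadric is then a common factor of $V$, a contradiction.
\end{proof}

\begin{Prop}\label{prop:three}
If $Z\subset X$ is invariant and irreducible of codimension $3$ and meets $X^+$, then $\mult_ZV<d$.
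\end{Prop}
\begin{proof}
If $Z$ has a cluster of four elements, then it is a translate of $\Delta_4$ and $n\geq8$. Lemma \ref{lem:diag} gives $\mult_ZV\leq d/3+3d/5<d$. If the largest cluster has three elements, the same lemma gives $\mult_ZV\leq2d/5+d/2<d$.

In the remaining cases, suppose that $\mult_ZV\geq d$. Recall that the points of multiplicity $d$ of a hypersurface of degree $d$ form a linear subspace. If all clusters are trivial, then $q(Z)$ lies in a proper linear subspace of $\PP^n$, which is impossible.

So assume that the largest cluster has two elements, and take a slice $T$ as in Lemma \ref{lem:slice}. There are at most three nontrivial clusters, so each contains an index greater than $3$. Hence a point of $Z\cap T$ has three distinct coordinates, one of which is some $t_j$. By symmetry, for every $j>3$ there is a point $p_j\in T$ with distinct coordinates, one of them $t_j$, where $V$ has multiplicity at least $d$.

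View $V|_T$ as a space of forms of degree $d$ on $T/S_3=\PP^3$. The image of $p_j$ is a point of multiplicity $d$, and it is a binary cubic vanishing at $t_j$. As $n-3\geq4$, these images do not all coincide. So all elements of $V|_T$ have multiplicity at least $d$ along a fixed line of $\PP^3$, and hence along a fixed irreducible curve $C\subset T$.

Since $T$ is general, $C$ lies in a component $Z'$ of codimension $2$ of the base locus of $V$. Moreover $T$ is transversal to $Z'$ at a general point of $C$, and near that point a general element of $V$ has constant multiplicity along $Z'$. Hence $\mult_{Z'}V=\mult_C(V|_T)\geq d$. This contradicts Proposition \ref{prop:two}.
\end{proof}

\begin{Cor}\label{cor:terminal}
Let $\M$ be an $S_n$-stable linear system on $Q$ of class $dH$, with $d>0$ and no fixed component. Then
\[
a(E)>\frac2d\ord_E\M
\]
for every exceptional prime divisor $E$ over $Q$.
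\end{Cor}
\begin{proof}
Let $V$ be the span of the forms $\prod_{\sigma\in S_n}\sigma(F)$, where $F$ runs through the equations of the members of $\M$. These forms are symmetric and invariant of degree $n!\,d$. Since $\M$ is $S_n$-stable, $\ord_EV=n!\ord_E\M$ for every $E$, and in particular $V$ has no common factor. So we may assume that $\M$ itself is given by a space $V$ as above.

As $Q^+\to Q$ is small, $E$ is exceptional over $Q^+$, with the same discrepancy. Pull $E$ back along the principal bundle $X^+\to Q^+$. This changes neither $a(E)$ nor $\ord_EV$, and the closure $Z\subset X$ of the centre is invariant, of codimension at least $2$.

If $a(E)\geq3$, Proposition \ref{prop:lct} gives
\[
\frac2d\ord_EV\leq\frac23\,(a(E)+1)<a(E).
\]
If $a(E)\leq2$, then $Z$ has codimension $2$ or $3$ by Remark \ref{rem:disc}. In codimension $2$ we conclude by that remark and Proposition \ref{prop:two}. In codimension $3$ we have $a(E)=2$ and $\ord_E=\mult_Z$, and we conclude by Proposition \ref{prop:three}.
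\end{proof}

We can now recover $Q$ from any $S_n$-model.

\begin{Prop}\label{prop:adjoint}
Let $Y$ be an $S_n$-model with canonical singularities. Let $A\not\sim0$ be a base point free Cartier divisor on $Y$ whose class is fixed by $S_n$. There is a rational number $t>0$ such that, for all sufficiently divisible $k>0$, the map defined by $|k(K_Y+tA)|$ is the given birational map $Y\dashrightarrow Q$ followed by an embedding of $Q$.
\end{Prop}
\begin{proof}
The strict transform $\M$ of $|A|$ on $Q$ is $S_n$-stable, has positive dimension and has no fixed component. Its class is therefore $dH$ with $d>0$. Take a common resolution $f\colon W\to Q$, $g\colon W\to Y$. Then
\[
K_W+t\,g^*A\sim_\QQ(td-2)f^*H+\sum_E\bigl(a(E)-t\ord_E\M\bigr)E,
\]
where $E$ runs through the finitely many $f$-exceptional prime divisors. By Corollary \ref{cor:terminal} we can choose $t>2/d$ so that all coefficients in the sum are positive. Since $K_W-g^*K_Y$ is effective and $g$-exceptional, we get
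\[
H^0\bigl(Y,k(K_Y+tA)\bigr)=H^0\bigl(W,k(K_W+t\,g^*A)\bigr)=H^0\bigl(Q,k(td-2)H\bigr).
\]
The result follows because $H$ is ample.
\end{proof}

\begin{Thm}\label{thm:main}
Let $n\geq7$.
\begin{enumerate}
\item The group $S_n$ is its own normalizer in $\Bir(M_{0,n})\simeq\Bir(\PP^{n-3})$, and it lies in no larger finite or algebraic subgroup.
\item Let $Y$ be an $S_n$-model and let $S_n\subset\Gamma\subset\Aut(Y)$. If the group $\Gamma$ fixes the class of a base point free Cartier divisor $A\not\sim0$, then $\Gamma=S_n$.
\item If an $S_n$-model $Y$ has canonical singularities and $-K_Y$ is ample, then $Y\dashrightarrow Q_n$ is an isomorphism.
\item Let $h\colon M_{0,n}\dashrightarrow B$ be dominant, with $0<\dim B<n-3$, and suppose that $S_n$ preserves the subfield $\CC(B)$. Then the components of a general fibre of $h$ are of general type.
\end{enumerate}
In particular, $Q_n$ is $S_n$-birationally superrigid.
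\end{Thm}
\begin{proof}
We start with (2). Passing to a functorial resolution, we may assume that $Y$ is smooth. The group $\Gamma$ acts on the linear system $|k(K_Y+tA)|$ of Proposition \ref{prop:adjoint}, and hence on the image $Q$ of the associated map. So $\Gamma\subset\Aut(Q)=S_n$, by Proposition \ref{prop:aut}.

For (3), apply Proposition \ref{prop:adjoint} to a very ample divisor $A=-mK_Y$. The divisor $K_Y+tA=(1-tm)K_Y$ is big, so it is ample. Its large multiples embed $Y$, and the image is $Q$.

For (4), we may assume that $B$ is projective and that $S_n$ acts regularly on it, not necessarily faithfully. Choose a smooth $S_n$-model $Y$ on which $h$ is a morphism. Let $A$ be the pull-back of a very ample class of $B$ fixed by $S_n$. By Proposition \ref{prop:adjoint} the divisor $K_Y+tA$ is big. Its restriction to a component of a general fibre is then big, and this restriction is the canonical class of the component.

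Now we prove (1). If $\varphi\in\Bir(Q)$ normalizes $S_n$, then $Q$ together with $\varphi$ is an $S_n$-model. The variety $Q$ is terminal, since $K_Q$ is $\QQ$-Cartier and $Q^+\to Q$ is small. By (3) we get $\varphi\in\Aut(Q)=S_n$.

Let $\Gamma\supset S_n$ be a finite or algebraic subgroup of $\Bir(M_{0,n})$. It acts regularly on some normal projective model $Y$. For finite $\Gamma$, take the normalization in $\CC(M_{0,n})$ of a projective model of the field of $\Gamma$-invariants. For algebraic groups this is the main theorem of \cite{Br}. Since $Y$ is rational, its Picard group is discrete, so $\Gamma$ acts on it through a finite group. Thus $\Gamma$ fixes a very ample class, and $\Gamma=S_n$ by (2).

Finally, let $Y\to B$ be an $S_n$-Mori fibre space equivariantly birational to $Q$. Its general fibre is Fano, so $B$ is a point by (4). Then $Y\dashrightarrow Q$ is an isomorphism by (3).
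\end{proof}

For a toroidal variety $Y$, let $\Aut^{\mathrm{tor}}(Y)$ be the group of toroidal automorphisms. As in \cite[Section 4]{AP}, let $\alpha_Y$ be its homomorphism to the automorphism group of the skeleton of $Y$.

\begin{Cor}\label{cor:toroidal}
Let $n\geq7$, and let $U\subset M_{0,n}$ be a nonempty $S_n$-stable open set. Then $\Aut(U)=S_n$. If an $S_n$-model $Y$ is a toroidal compactification of $U$, then $\Aut^{\mathrm{tor}}(Y)=S_n$ and $\alpha_Y$ is injective. Moreover $\Aut(Y)=\Aut^{\mathrm{tor}}(Y)$ if and only if $\Aut(Y)$ fixes an ample class.
\end{Cor}
\begin{proof}
The variety $U$ is open in $(\PP^1\setminus\{0,1,\infty\})^{n-3}$, so it is of log general type. Such a variety has a finite automorphism group \cite[Chapter 11]{Ii}. Theorem \ref{thm:main}(1) gives $\Aut(U)=S_n$, and hence $\Aut^{\mathrm{tor}}(Y)=S_n$. An element of the kernel of $\alpha_Y$ preserves each component of $Y\setminus U$. It therefore multiplies each unit on $U$ by a constant, and it is trivial by Remark \ref{rem:cross}. The last assertion follows from Theorem \ref{thm:main}(2).
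\end{proof}

\section{Final remarks and further questions}

The bound $n\geq7$ in Theorem \ref{thm:main}(3) cannot be lowered to $n\geq6$. The projective dual of the Segre cubic $Q_6$ is the Igusa quartic, which is a second Fano $S_6$-model with canonical singularities.

For large $n$, superrigidity persists for the alternating group.

\begin{Prop}\label{prop:alt}
For $n\geq20$ the variety $Q_n$ is $A_n$-birationally superrigid.
\end{Prop}
\begin{proof}
For an irreducible $Z\subset X$, let $Z'$ be the union of its $A_n$-translates. We claim that $Z'$ is $S_n$-stable if it has codimension $2$ and meets a slice of dimension $2$ in $\delta\leq8$ points.

The class of $Z'$ is $\delta\sum_{i<j}h_ih_j$, where $h_i$ is the class of a fibre of $x_i$. Let $\PP^3$ be the space of bilinear forms $\ell(x_1,x_2)$. Push forward the divisor $\{\ell(x_1,x_2)=0\}$ of $\PP^3\times Z'$ to $\PP^3\times(\PP^1)^{n-2}$. The equation $\Phi(\ell;x_3,\ldots,x_n)$ of the result has degree $2\delta\leq16$ in each $x_j$. For general $x_3,\ldots,x_n$ it is the Chow form of the intersection of $Z'$ with the corresponding slice. The form $\Phi$ is fixed by the perfect group $A_{n-2}$, so it is the sum of a symmetric and an alternating form. A nonzero alternating form has degree at least $n-3>16$ in each variable. So $\Phi$ is symmetric, and $Z'$ and $(34)Z'$ have the same intersection with a slice. They share a component and hence coincide, which proves the claim.

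By the equivariant Noether--Fano criterion \cite[Chapter 3]{CS2}, it suffices to prove $a(E)\geq\frac2d\ord_E\M$ for all exceptional $E$ and all $A_n$-stable linear systems $\M$ of class $dH$ with no fixed component. As in Corollary \ref{cor:terminal}, we may assume that $\M$ is given by a space $V$ of invariant forms fixed by $A_n$. It is enough to extend Propositions \ref{prop:lct} and \ref{prop:two} to $V$. Indeed, the first gives the non-strict inequality when $a(E)\geq2$, and the second when $a(E)=1$.

Let $Z$ be a non-klt component as in the proof of Proposition \ref{prop:lct}. If $Z'$ is $S_n$-stable, that proof applies unchanged. Otherwise no transposition preserves $Z$, so all clusters of $Z$ are trivial. Then $Z'$ meets a slice of dimension $r$ in $\frac12r!\deg q(Z)$ points. By Lemma \ref{lem:nadel} this number is at most $2^r$. By \eqref{eq:deg} we get $r=2$, with at most $4$ points, which contradicts the claim.

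If $\mult_ZV\geq d/2$ for an invariant $Z$ of codimension $2$, then B\'ezout's theorem on a slice gives $\delta\leq8$. So $Z'$ is $S_n$-stable. The symmetric forms $F\cdot(12)F$, with $F\in V$, then have degree $2d$, no common factor, and multiplicity at least $d$ along $Z$. This contradicts Proposition \ref{prop:two}.
\end{proof}

Two problems are left open by Theorem \ref{thm:main}.
\begin{enumerate}
\item Is $\Aut(Y)=S_n$ for every $S_n$-model $Y$? In a counterexample, $\Aut(Y)$ would be infinite and discrete, and would fix no nonzero base point free class.
\item Is there an equivariant dominant rational map from $M_{0,n}$ to a variety of smaller dimension on which $S_n$ acts faithfully? Equivalently, is the essential dimension of $S_n$ smaller than the bound $n-3$ of \cite{BR}? Our theorem shows only that the fibres of such a map would be of general type.
\end{enumerate}

\begin{thebibliography}{99}

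\bibitem{AP} A. Abreu and M. Pacini,
\emph{The automorphism group of $M_{0,n}^{\mathrm{trop}}$ and $\overline{M}_{0,n}^{\mathrm{trop}}$},
J. Combin. Theory Ser. A {\bf 154} (2018).

\bibitem{Av} A. Avilov,
\emph{Automorphisms of singular three-dimensional cubic hypersurfaces},
arXiv:1603.04087.

\bibitem{BoM} M. Bolognesi and A. Massarenti,
\emph{Birational geometry of moduli spaces of configurations of points on the line},
arXiv:1702.00068.

\bibitem{Br} M. Brion,
\emph{On models of algebraic group actions},
Proc. Indian Acad. Sci. Math. Sci. {\bf 132} (2022).

\bibitem{BM} A. Bruno and M. Mella,
\emph{The automorphism group of $\overline{M}_{0,n}$},
J. Eur. Math. Soc. {\bf 15} (2013), 949--968.

\bibitem{BR} J. Buhler and Z. Reichstein,
\emph{On the essential dimension of a finite group},
Compositio Math. {\bf 106} (1997), 159--179.

\bibitem{CSZ} I. Cheltsov, A. Sarikyan and Z. Zhuang,
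\emph{Birational rigidity and alpha invariants of Fano varieties},
arXiv:2304.11333.

\bibitem{CS} I. Cheltsov and C. Shramov,
\emph{Five embeddings of one simple group},
Trans. Amer. Math. Soc. {\bf 366} (2014), 1289--1331.

\bibitem{CS2} I. Cheltsov and C. Shramov,
\emph{Cremona groups and the icosahedron},
CRC Press, 2016.

\bibitem{dFEM} T. de Fernex, L. Ein and M. Musta\c{t}\u{a},
\emph{Bounds for log canonical thresholds with applications to birational rigidity},
Math. Res. Lett. {\bf 10} (2003), 219--236.

\bibitem{DI} I. Dolgachev and V. Iskovskikh,
\emph{Finite subgroups of the plane Cremona group},
in: Algebra, Arithmetic, and Geometry, Vol. I, Progr. Math. {\bf 269} (2009), 443--548.

\bibitem{EH} D. Eisenbud and J. Harris,
\emph{On varieties of minimal degree (a centennial account)},
Proc. Sympos. Pure Math. {\bf 46} (1987), 3--13.

\bibitem{FH} W. Fulton and J. Harris,
\emph{Representation theory},
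Graduate Texts in Mathematics {\bf 129}, Springer, 1991.

\bibitem{HTZ} B. Hassett, Yu. Tschinkel and Z. Zhang,
\emph{Rationality of forms of $\overline{\mathcal M}_{0,n}$},
arXiv:2402.03062.

\bibitem{Ii} S. Iitaka,
\emph{Algebraic geometry},
Graduate Texts in Mathematics {\bf 76}, Springer, 1982.

\bibitem{Ka} S. Kannan,
\emph{Symmetries of tropical moduli spaces of curves},
Trans. Amer. Math. Soc. {\bf 374} (2021).

\bibitem{KMc} S. Keel and J. McKernan,
\emph{Contractible extremal rays on $\overline{M}_{0,n}$},
in: Handbook of Moduli, Vol. II, International Press, 2013, 115--130.

\bibitem{KM} J. Koll\'ar and S. Mori,
\emph{Birational geometry of algebraic varieties},
Cambridge University Press, 1998.

\bibitem{La} R. Lazarsfeld,
\emph{Positivity in algebraic geometry II},
Springer, 2004.

\bibitem{Ma} A. Massarenti,
\emph{The automorphism group of $\overline{M}_{g,n}$},
J. London Math. Soc. {\bf 89} (2014), 131--150.

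\bibitem{MM} A. Massarenti and M. Mella,
\emph{On the automorphisms of Hassett's moduli spaces},
Trans. Amer. Math. Soc. {\bf 369} (2017).

\end{thebibliography}
\end{document}
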